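# Secret key agreement between two users with limited discussion is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two users wish to agree on a secret key from a finite memoryless source by interactive public discussion of limited total rate. There are no helpers, and the wiretapper has no side information. The known expression for the secrecy capacity involves arbitrarily many auxiliary random variables, and an exact finite characterization has been sought since the problem was posed. We prove that the exact problem is undecidable, already on fixed alphabets. More precisely, every effectively closed subset of a cube is the set of parameters at which the standard single-letter converse is tight, for some rationally parametrized family of sources. The proof has two parts. First, the biconvex hull of a finite set can encode any Diophantine equation. Second, any such hull can be built into a two-user source. It also follows that the exact information complexity of a fixed Boolean function is undecidable, and so is the existence of statistically secure two-party protocols for a finite randomized function.

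## I. Introduction

Secret key agreement by public discussion was introduced by Maurer [1] and by Ahlswede and Csiszár [2]. Csiszár and Narayan added rate constraints [3] and more users [4]. The basic question is how much key a given rate of discussion can buy. Of particular interest is the communication complexity, the least rate that attains the unconstrained secrecy capacity.

Exact answers are known for structured sources. Chan [5] gave a single-letter converse for arbitrary sources and proved it tight for hypergraphical sources, where it becomes a linear program. For arbitrary sources the problem has remained open even with two users. Tyagi [6] characterized the two-user communication complexity, and Liu, Cuff and Verdú [7] the whole tradeoff. Both expressions use one auxiliary random variable per round, with no limit on the number of rounds. Tyagi asked for a single-letter characterization, and [5] names the unbounded number of auxiliary variables as the obstacle in the two-user case.

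There were reasons to expect a solution. The two-user problem single-letterizes, so block length plays no role. Its value is a marginally concave envelope of an explicit function on a finite-dimensional simplex [7], [8]. The closely related information complexity of a function can be approximated to any accuracy, as shown by Braverman and Schneider [9]. The negative results we know of are weaker or concern other settings. Additional rounds can save much discussion [10], and Wyner's common information is NP-hard to compute [11]. Undecidability is known for network coding [12] and for limits of entropy functions [13], where many random variables of unbounded alphabet size are involved.

In this work, we show that interaction alone makes the two-user problem universal for computation. The set of sources for which the converse of [5], [6] is tight can trace out any effectively closed set. Hence no algorithm, finite formula or decidable condition can tell when that converse is tight. The results concern exact values and do not rule out numerical approximation.

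The proof views a protocol as a bi-martingale in the sense of Aumann and Hart [14], as is implicit in [7], [8]. We borrow the local nature of separately convex hulls [15], [16], the encoding of polynomials by stochastic matrices from the theory of probabilistic automata [17], and the link between common information and largest bicliques, which is also used in [11]. The new ingredients are the two constructions in Theorems 2 and 3.

Section II formulates the problem, and Section III gives the main results. Section IV applies them to information complexity and secure computation. Section V lists what is left open. The longer proofs are in the appendix.

## II. Problem formulation

Let $(X,Y)$ have distribution $P$ on a finite set $\mathcal X\times\mathcal Y$. User 1 observes $n$ i.i.d. samples of $X$, and user 2 the corresponding samples of $Y$. They may randomize privately. They exchange finitely many public messages, and then each outputs a key.

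A pair $(r_{\rm K},R)$ is *achievable* if there are schemes with at most $n(R+o(1))$ bits of discussion and at least $n(r_{\rm K}-o(1))$ bits of key that meet the following condition. Up to $o(1)$ in total variation, the two keys are equal, uniform and independent of the discussion.

The *secrecy capacity* $C_{\rm S}(R)$ is the largest achievable $r_{\rm K}$ at rate $R$. The *communication complexity* $R_{\rm S}$ is the least $R$ with $C_{\rm S}(R)=I(X;Y)$.

By a *protocol* we mean a finite private-coin exchange of finitely valued messages on one sample $(X,Y)$. Its transcript is denoted by $U$. By [7, Theorem 1], the achievable pairs form the closure of the set of pairs with

$$r_{\rm K}\le I(X;Y)-I(X;Y|U),\qquad R\ge I(U;X|Y)+I(U;Y|X) \tag{1}$$

for some protocol. Write $R_{\rm CO}=H(X|Y)+H(Y|X)$ for the rate of communication for omniscience. The last expression in (1) equals $R_{\rm CO}-H(X,Y|U)+I(X;Y|U)$. Therefore

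$$R_{\rm S}\le R_{\rm CO}-b\iff\text{there are protocols with } I(X;Y|U)\to0,\ \ \liminf H(X,Y|U)\ge b. \tag{2}$$

For two users, the converse of [5] replaces $U$ in (1) by an arbitrary auxiliary variable. At the maximum key rate it gives the bound of [6],

$$R_{\rm S}\ \ge\ R_{\rm W}:=C_{\rm W}-I(X;Y). \tag{3}$$

Here $C_{\rm W}$ is Wyner's common information, the minimum of $I(X,Y;W)$ over all $W$ given which $X$ and $Y$ are independent.

A set $\Omega\subseteq[0,1]^\nu$ is *effectively closed* if its complement in the cube is the union of a computably enumerable family of open balls, with rational radii and rational centers in the cube. A quantity is *rational in $s$* if it is a ratio of polynomials in $s$ with rational coefficients, whose denominator does not vanish on the cube.

Finally, consider pairs $z=(p,q)$ of real vectors indexed by finite sets $\mathcal I$ and $\mathcal J$, each with entries summing to $1$.

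- A *split* replaces $z$ by a finitely valued random pair that has mean $z$ and changes only $p$ or only $q$.
- A pair is *reducible* to a finite set $\mathcal K$ if, for every $\epsilon>0$, a finite tree of splits through pairs of probability vectors takes it into $\mathcal K$ with probability at least $1-\epsilon$.
- A function is *biconvex* if it is convex in $p$ for each $q$ and in $q$ for each $p$.

Let $\phi_{\mathcal K}$ be the supremum of all biconvex functions that lie below the Euclidean distance ${\rm dist}(\cdot,\mathcal K)$. Its zero set is the *biconvex hull* of $\mathcal K$.

Suppose a protocol is run on independent inputs with laws $p$ and $q$. The inputs stay independent given the transcript, and each message is a split of the pair of posteriors. Jensen's inequality gives

$$\phi_{\mathcal K}(p,q)\le E\,{\rm dist}\big((p_U,q_U),\math K\big). \tag{4}$$

## III. Main results

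**Theorem 1.** *For every effectively closed set $\Omega\subseteq[0,1]^\nu$, there are finite alphabets, an integer $\beta$, and sources $P_s$ for $s\in[0,1]^\nu$ with the following properties. The sources have a common support, and their probabilities are rational in $s$. For all $s$,*

$$R_{\rm W}(P_s)=R_{\rm CO}(P_s)-\log\beta,$$

*and*

$$R_{\rm S}(P_s)=R_{\rm W}(P_s)\iff s\in\Omega .$$

The converse bound for these sources is an explicit expression. The only question is whether $\log\beta$ bits per sample can be saved over omniscience without losing any key.

To state the consequences, we need a notion of formula. A *finite formula* is an expression built from the source probabilities and real constants by finitely many arithmetic operations, logarithms, exponentials, and suprema or infima over finitely many real variables. The variables may be subject to equations and inequalities of the same kind. Every single-letter or $k$-letter expression with finitely many auxiliary variables of bounded cardinality is a finite formula. This holds however the maximizations and minimizations are nested.

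**Corollary 1.**

1. *There are fixed alphabets on which no algorithm decides, given a rational source, whether $R_{\rm S}=R_{\rm W}$. There is also a fixed integer $\beta$ such that no algorithm decides on these alphabets whether $C_{\rm S}(R_{\rm CO}-\log\beta)=I(X;Y)$.*
2. *There are fixed alphabets on which neither $R_{\rm S}$ nor $C_{\rm S}(R)$ is given by a finite formula.*
3. *There is a family $P_s$, rational in $s\in[0,1]$, for which (3) is tight at some $s$ but at no computable $s$.*

*Proof.* For the first part, take $\Omega=\{0\}\cup\{1/j:\text{the $j$th Turing machine does not halt}\}$. This set is effectively closed. The source $P_{1/j}$ is rational and can be computed from $j$.

For the second part, take $\Omega=\{0\}\cup\{1/j:j\ge1\}$. A finite formula for either quantity would make $\Omega$ first-order definable in the real field with exponentiation. By Wilkie's theorem [18], every subset of $\mathbb R$ definable there is a finite union of points and intervals, which $\Omega$ is not.

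For the third part, take a nonempty effectively closed set with no computable point [19]. ∎

Theorem 1 follows from two constructions. The first is purely geometric. It shows in particular that membership in the biconvex hull of a finite set of rational points is undecidable.

**Theorem 2.** *For every effectively closed $\Omega\subseteq[0,1]^\nu$, there are a finite set $\mathcal K$ of pairs of positive rational probability vectors, and pairs $z_s=(p_s,q_s)$ of positive probability vectors that are rational in $s$, such that:*

- *(a) If $s\in\Omega$, then $z_s$ is reducible to $\mathcal K$.*
- *(b) If $s\notin\Omega$, then $\phi_{\mathcal K}(z_s)>0$.*
- *(c) For every $s$, there is a distribution $\lambda_s$ on $\mathcal K$, rational in $s$, with*
$$p_s\otimes q_s=\sum_{(a,b)\in\mathcal K}\lambda_s(a,b)\,a\otimes b .$$
*For $s\in\Omega$, the splits in (a) can be chosen so that the law of the end point tends to $\lambda_s$.*

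*Proof.* See Appendix A. ∎

The idea is that user 1 stores a vector in her posterior, while the posterior of user 2 acts as a program counter. Each forced split applies a matrix to the stored vector or moves the counter. Half of the probability exits into $\mathcal K$ at every step. The other half goes on to apply every word over a finite set of matrices, and each result must pass a linear test.

In key agreement we cannot choose the set of good posteriors, because it is dictated by entropy. The second construction shows that entropy can nevertheless be made to single out any finite set. A *biclique* of $G\subseteq\mathcal X\times\mathcal Y$ is a nonempty product set contained in $G$. Its *size* is its number of pairs.

**Theorem 3.** *Let $\mathcal K$ be a nonempty finite set of pairs of rational probability vectors. There are a set $G\subseteq\mathcal X\times\mathcal Y$, whose largest bicliques have size $\beta$, and linear maps $p\mapsto f_p\in\mathbb R^{\mathcal X}$ and $q\mapsto g_q\in\mathbb R^{\mathcal Y}$ with rational coefficients, with the following properties. For positive probability vectors $p$ and $q$, the vectors $f_p$ and $g_q$ are positive, and the source*

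$$P(x,y)\ \propto\ 1_G(x,y)\,f_p(x)\,g_q(y) \tag{5}$$

*satisfies:*

- *(a) If $(p,q)$ is reducible to $\mathcal K$, then for every $\epsilon>0$ some protocol ends, with probability at least $1-\epsilon$, in a posterior that is uniform on a largest biclique. Hence $R_{\rm S}\le R_{\rm CO}-\log\beta$.*
- *(b) If $R_{\rm S}\le R_{\rm CO}-\log\beta$, then $\phi_{\mathcal K}(p,q)=0$.*
- *(c) If $p\otimes q$ is a convex combination of the matrices $a\otimes b$ with $(a,b)\in\mathcal K$, then $R_{\rm W}=R_{\rm CO}-\log\beta$.*

*Proof.* See Appendix B. ∎

*Proof of Theorem 1.* Apply Theorem 3 to the set $\mathcal K$ of Theorem 2, and let $P_s$ be the source (5) at $z_s$. Parts (c) of the two theorems give the value of $R_{\rm W}$. If $s\in\Omega$, parts (a) and the bound (3) give $R_{\rm S}=R_{\rm W}$. If $s\notin\Omega$, parts (b) give $R_{\rm S}>R_{\rm W}$. ∎

## IV. Reduction to related problems

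The zero-error *information complexity* ${\rm IC}_P(F)$ of a function $F$ is the infimum of $I(U;X|Y)+I(U;Y|X)$ over the protocols that compute $F$ correctly on all inputs. It can be approximated to any accuracy [9]. The next result shows that approximation cannot be upgraded to exact evaluation.

**Proposition 1.** *Let $G$ be the support of the sources in Theorem 1, and let $F=1_G$. Then ${\rm IC}_{P_s}(F)=R_{\rm CO}(P_s)-\log\beta$ if and only if $s\in\Omega$. Hence there is a fixed Boolean function for which this equality is undecidable on rational distributions. There is also one whose information complexity is not given by a finite formula in the distribution.*

*Proof.* Suppose a protocol computes $F$ on all inputs. Each transcript of positive probability under $P_s$ has output $1$, so its rectangle lies in $G$. By (5), the posterior is then a product distribution. So (1) gives ${\rm IC}_{P_s}(F)\ge R_{\rm S}(P_s)\ge R_{\rm W}(P_s)$, and the last inequality is strict for $s\notin\Omega$.

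For $s\in\Omega$, take the protocol of Theorem 3(a), extended arbitrarily to inputs outside $G$. If it ends on a largest biclique, each user says whether his or her input lies on the corresponding side of it. If either says no, or if it does not end on a largest biclique, both reveal their inputs. This protocol computes $F$ on all inputs, and its cost tends to $R_{\rm CO}-\log\beta$ as $\epsilon\to0$.

The last two claims follow as in Corollary 1. ∎

Next, let $F(\omega|x,y)$ be a randomized function with finite input and output sets. Consider a protocol whose common output $\omega$ is determined by the transcript. It is *$\epsilon$-secure* for $F$, against semi-honest users, if there are simulators $\sigma_1,\sigma_2$ with the following property. For every $(x,y)$, the law of $(U,\omega)$ is within $\epsilon$ in total variation of both

$$F(\omega|x,y)\,\sigma_1(U|x,\omega)\qquad\text{and}\qquad F(\omega|x,y)\,\sigma_2(U|y,\omega).$$

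Call $F$ *securely computable* if it has an $\epsilon$-secure protocol for every $\epsilon>0$. For deterministic functions, secure computability has a simple combinatorial test [20], [21]. For randomized functions, Basu, Khorasgani, Maji and Nguyen [22] used lamination hulls to decide whether a perfectly secure protocol with a given number of rounds exists. Without a bound on the rounds, there is no test for statistical security.

**Proposition 2.** *There are fixed input and output sets on which no algorithm decides whether a randomized function with rational probabilities is securely computable.*

*Proof.* In the notation of Theorem 2, define for $\omega=(a,b)\in\mathcal K$

$$F_s(\omega|x,y)=\lambda_s(\omega)\,\frac{a(x)\,b(y)}{p_s(x)\,q_s(y)}.$$

By Theorem 2(c), this is a conditional distribution. It suffices to show that $F_s$ is securely computable if and only if $s\in\Omega$. We can then choose $\Omega$ as in the first part of Corollary 1.

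Let $s\in\Omega$. A split $p=\sum_c\pi_cp_c$ is carried out by user 1 sending $c$ with probability $\pi_cp_c(x)/p(x)$, and likewise for user 2. Consider a path of probability $\pi$ in the tree of splits that ends at $(a,b)\in\mathcal K$. On input $(x,y)$ it is followed with probability $\pi\,a(x)b(y)/(p_s(x)q_s(y))$. So, given the end point, the path does not depend on the inputs. Output the end point. By Theorem 2(a) and (c), the security error tends to $0$.

Conversely, take an $\epsilon$-secure protocol and fix an input $y_0$. Below, the constants in $O(\cdot)$ may depend on $s$. If $\lambda_s(\omega)>0$, then $F_s(\omega|x,y)>0$ for all inputs. Comparing the two simulators on input $(x,y_0)$ shows that $\sigma_1(\cdot|x,\omega)$ is within $O(\epsilon)$ of $\sigma_2(\cdot|y_0,\omega)$. So on every input, the law of $(U,\omega)$ is within $O(\epsilon)$ of $F_s(\omega|x,y)\sigma_2(U|y_0,\omega)$.

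Now draw the inputs from $p_s\otimes q_s$. Under the last law, the posterior given $U$ and $\omega=(a,b)$ is exactly $a\otimes b$. Hence the true posteriors are within $O(\epsilon)$ of $\mathcal K$ on average. By (4), $\phi_{\mathcal K}(z_s)=O(\epsilon)$. If such protocols exist for every $\epsilon$, Theorem 2(b) gives $s\in\Omega$. ∎

## V. Challenges

The alphabets in Theorem 1 are very large. For binary sources, the communication complexity was analyzed in [7]. It would be interesting to know the smallest alphabets on which tightness of (3) is undecidable.

Our sources contain zeros, and the undecidability appears at the maximum key rate. We have not proved the same for sources of full support or for smaller key rates. The sources are also not finite linear, so the results say nothing about the conjecture in [5] on that class.

Finally, our protocols approach the optimum only as the number of rounds grows. We leave open whether one can decide if some finite number of rounds attains $R_{\rm S}$ exactly.

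## Appendix

### A. Proof of Theorem 2

We write $\mathbf e_j$ for the standard basis vectors. For a word $w=c_1\cdots c_t$, we write $M_w=M_{c_t}\cdots M_{c_1}$. The empty word gives the identity.

#### 1) Encoding $\Omega$ by matrices

**Lemma 1.** *There are rational column-stochastic $d\times d$ matrices $M_1,\dots,M_k$, a rational linear form $\ell$ with coefficients in $[-1,1]$, and probability vectors $u_s$ that are rational in $s$, such that*

$$s\in\Omega\iff\ell(M_wu_s)\ge0\ \text{ for all words }w, \tag{6}$$

$$\ell(u_s)\ge(2k+2)\,|\ell(M_wu_s)|\quad\text{for all $s$ and all nonempty }w. \tag{7}$$

*Proof.* The complement of $\Omega$ is a union of balls $\|bs-a\|^2<c^2$. Here $(a,b,c)$ ranges over a computably enumerable set $\mathcal E\subseteq\mathbb N^{\nu+2}$ on which $b\ge1$.

By the Davis–Putnam–Robinson–Matiyasevich theorem [23], there is an integer polynomial $D$ such that $(a,b,c)\in\mathcal E$ if and only if $D(a,b,c,y)=0$ for some tuple $y$ of natural numbers. For $x=(a,b,c,y)\in\mathbb N^k$, put

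$$\Phi(s,x)=\|bs-a\|^2-c^2+(c^2+1)D(x)^2 .$$

If $D(x)\neq0$, then $\Phi\ge1$. If $D(x)=0$, then $\Phi<0$ exactly when $s$ lies in the ball. So $s\in\Omega$ if and only if $\Phi(s,x)\ge0$ for all $x$. Also $\Phi(s,0)\ge1$, because $b\geq1$ on $\mathcal E$.

Let $m(s,x)$ list the monomials in $(s,x)$ of degree at most $\deg\Phi$, and let $d-1$ be their number. By the binomial theorem, $m(s,x+\mathbf e_c)=N_c\,m(s,x)$ for nonnegative integer matrices $N_1,\dots,N_k$.

Define $\ell$ to vanish on the $d$th coordinate and to satisfy $\ell(m(s,x),0)=\rho\,\Phi(s,x)$. Choose the rational number $\rho\in(0,1]$ small enough that the coefficients of $\ell$ lie in $[-1,1]$. Let $u_s=(m(s,0),0)/\|m(s,0)\|_1$. Then $\ell(u_s)\ge\rho/d$.

Choose a rational $\theta>0$ such that every column of every $\theta N_c$ sums to at most $\rho/(d(2k+2))$. Let $M_c$ act as $\theta N_c$ on the first $d-1$ coordinates, send the missing mass to the last coordinate, and fix that coordinate. Then (7) holds.

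Moreover, $\ell(M_wu_s)$ is a positive multiple of $\Phi(s,x)$, where $x$ counts the occurrences of each letter in $w$. This gives (6). ∎

#### 2) The set $\mathcal K$

Let $\Gamma$ be the following directed graph. It has a hub $h$, and $k$ directed cycles of length $6$ that pass through $h$ and are otherwise disjoint. It has one more edge $e_\star$, from $h$ to a sink $\star$. As an undirected graph, $\Gamma$ is simple, bipartite and has no $4$-cycle. Call its sides $V_1\ni\star$ and $V_2\ni h$.

Attach a stochastic matrix $M_e$ to each edge $e$:

- The edge leaving $h$ on the $c$th cycle carries $M_c$.
- The edge $e_\star$ carries the matrix $M_\star$ that maps a probability vector $u$ to $\frac{1+\ell(u)}2\mathbf e_1+\frac{1-\ell(u)}2\mathbf e_2$.
- Every other edge carries the identity.

We work with pairs $z=(p,q)$, where $p=(p_i)_{i\in V_1}$ consists of blocks $p_i\in\mathbb R^d$ and $q\in\mathbb R^{V_2}$. The entries of $p$ sum to $1$, as do those of $q$. Negative entries are allowed for now. Put $Z_{ij}(z)=q_jp_i\in\mathbb R^d$, and write $Z_e$ for $Z_{ij}$ when the edge $e$ has ends $i$ and $j$.

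For such an edge and a vector $u$ with entries summing to $1$, let $z(e,u)$ be the pair with $p_i=u$, all other blocks zero, and $q=\mathbf e_j$.

Suppose that $e\ne e_\star$ enters the vertex $v$, which has $n_v\geq1$ outgoing edges. Define the *exit point*

$$y(e,u)=2z(e,u)-\frac1{n_v}\sum_{e'\text{ leaves }v}z(e',M_{e'}u).$$

If $v\in V_2$, all points in this formula have the same $q$. If $v\in V_1$, the matrices $M_{e'}$ are identities, so they all have the same $p$. Thus

$$z(e,u)=\frac12\,y(e,u)+\frac1{2n_v}\sum_{e'\text{ leaves }v}z(e',M_{e'}u) \tag{8}$$

is a split. The nonzero blocks of $y(e,u)$ are $Z_e=2u$ and $Z_{e'}=-M_{e'}u/n_v$.

Let $\mathcal K$ consist of the exit points $y(e,\mathbf e_j)$, for $e\ne e_\star$ and $1\le j\le d$, together with the two *sink points*

$$z_1=z(e_\star,\mathbf e_1),\qquad z_2=z\big(e_\star,\tfrac12(\mathbf e_1+\mathbf e_2)\big).$$

For every probability vector $u$ we have

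$$y(e,u)=\sum_ju(j)\,y(e,\mathbf e_j),\qquad z(e_\star,M_\star u)=\ell(u)z_1+(1-\ell(u))z_2, \tag{9}$$

and only $p$ varies in each sum. The first identity is a split. The second is a split when $\ell(u)\ge0$.

Fix an edge $e_0$ that enters $h$, and let $z_s=z(e_0,u_s)$.

All points defined above from probability vectors $u$ have entries at least $-1$. At the end of the proof, we shrink all points toward the pair of uniform vectors by one small rational factor, which makes these points positive. This map is a similarity that acts linearly on $p$ and on $q$ separately. It preserves splits, the sign of $\phi_{\mathcal K}$, and linear relations among the matrices $p\otimes q$. So it suffices to prove (a)–(c) before shrinking.

#### 3) Proof of (a) and (c)

Start at $z_s$ and apply (8) repeatedly, stopping at an exit point or on the edge $e_\star$. The probability of continuing beyond $t$ steps is at most $2^{-t}$. The points reached on $e_\star$ are $z(e_\star,M_\star M_wu_s)$, with probabilities $\pi(w)$ that do not depend on $s$. The empty word has probability $1/(2k+2)$.

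If $s\in\Omega$, then (6) shows that all these stopping points can be split into $\mathcal K$ by (9). This proves (a).

For any $s$, the matrix $p\otimes q$ is a martingale along the splits. Substituting (9) at the stopping points writes $p_s\otimes q_s$ as a combination of the matrices of $\mathcal K$, with coefficients $\lambda_s$ that sum to $1$. The only coefficient that is not evidently nonnegative is

$$\lambda_s(z_1)=\sum_w\pi(w)\,\ell(M_wu_s).$$

It is nonnegative by (7). For $s\in\Omega$, the vector $\lambda_s$ is the limiting law of the end point.

It remains to see that $\lambda_s$ is rational in $s$. Let $\mu_e$ be the expected sum of the vectors $u$ over all visits to points $z(e,u)$. For an edge $e'$ leaving $v$,

$$\mu_{e'}=1_{\{e'=e_0\}}\,u_s+\frac1{2n_v}M_{e'}\sum_{e\text{ enters }v}\mu_e .$$

The right side is a contraction in the $\ell_1$ norm. So the solution is unique, and it is linear in $u_s$ with rational coefficients. By (9), the same is true of $\lambda_s$. This proves (c).

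#### 4) A maximum principle

Write $\phi=\phi_{\mathcal K}$ and $\mathcal H=\{\phi=0\}$. The function $\phi$ is biconvex and nonnegative. It is $1$-Lipschitz, because a biconvex minorant of the distance remains one after translating by a vector and subtracting the length of that vector. It also dominates the distance to the convex hull of $\mathcal K$. Hence $\mathcal H$ is compact and contains $\mathcal K$.

The next lemma is a form of the known locality of such hulls [15], [16].

**Lemma 2.** *Let $\mathcal H=\mathcal H_1\cup\mathcal H_2$ with both sets closed. If a continuous biconvex function $\psi$ is nonpositive on $\mathcal H_1\cap(\mathcal K\cup\mathcal H_2)$, then it is nonpositive on $\mathcal H_1$.*

*Proof.* Suppose $\psi(z^*)=2\eta>0$ for some $z^*\in\mathcal H_1$. The compact set $\{z\in\mathcal H_1:\psi(z)\ge\eta\}$ misses $\mathcal K\cup\mathcal H_2$. Choose a bounded open neighborhood $O$ of this set whose closure also misses $\mathcal K\cup\mathcal H_2$.

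No point of $\partial O$ with $\psi\ge\eta$ lies in $\mathcal H$. By compactness, for small $\epsilon>0$,

$$\epsilon(\psi-\eta)<\phi\ \text{ on }\partial O,\qquad \epsilon(\psi-\eta)\le{\rm dist}(\cdot,\mathcal K)\ \text{ on }O.$$

Define $\tilde\phi=\max\{\phi,\epsilon(\psi-\eta)\}$ on $O$, and $\tilde\phi=\phi$ elsewhere. This function equals $\phi$ near $\partial O$. So it is locally biconvex, and therefore biconvex. It lies below the distance, so $\tilde\phi\le\phi$. But $\tilde\phi(z^*)=\epsilon\eta>0=\phi(z^*)$, a contradiction. ∎

#### 5) Proof of (b)

Suppose $i\in V_1$ and $j\in V_2$ are not adjacent. The entries of $\pm Z_{ij}$ are bilinear and vanish on $\mathcal K$. By Lemma 2 with $\mathcal H_2=\emptyset$, they vanish on $\mathcal H$.

So for $(p,q)\in\mathcal H$, the nonzero blocks of $p$ and the nonzero entries of $q$ span a complete bipartite subgraph of $\Gamma$. There is no $4$-cycle, so this subgraph is a star. Hence $\mathcal H$ is the union of the closed sets

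$$\Sigma_v=\{z\in\mathcal H: Z_e(z)=0\text{ for all edges $e$ not incident to }v\}.$$

If $v\ne v'$, every point of $\Sigma_v\cap\Sigma_{v'}$ has the form $z(e,u)$, where $e$ joins $v$ and $v'$. An exit point $y(e,\mathbf e_j)$ has at least two nonzero blocks, so it lies in $\Sigma_v$ only for the head $v$ of $e$.

Call a linear form $\ell'$ *valid at $e$* if $\ell'(u)\ge0$ whenever $z(e,u)\in\mathcal H$. We claim:

1. The form $\ell'(u)=u(1)-u(2)$ is valid at $e_\star$.
2. If $e$ enters $v$, $e'$ leaves $v$, and $\ell'$ is valid at $e'$, then $\ell'\circ M_{e'}$ is valid at $e$.

We prove the two claims together. For the first, put $v=\star$, $e=e_\star$ and $\gamma=Z_{e_\star}$. For the second, put

$$\gamma=Z_{e'}+\frac1{2n_v}M_{e'}\sum_{e''\text{ enters }v}Z_{e''}.$$

Let $\mathcal N$ be the set of in-neighbors of $v$. Let $m(z)$ be the sum of the entries of the blocks $Z_{e''}(z)$ over all edges $e''$ whose head is in $\mathcal N$. No edge incident to $v$ has its head in $\mathcal N$, so $m=0$ on $\Sigma_v$. No edge joins two vertices of $\mathcal N$, so $m=2$ at every exit point whose head is in $\mathcal N$.

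Let $\mathcal H_1$ be the union of the $\Sigma_w$ with $w\in\mathcal N\cup\{v\}$, and let $\mathcal H_2$ be the union of the others. For a constant $C>0$, consider the bilinear function

$$\psi=-\ell'(\gamma)-Cm .$$

We check the hypothesis of Lemma 2.

- A point of $\mathcal H_1\cap\mathcal H_2$ is some $z(e'',u)$, where exactly one end of $e''$ is in $\mathcal N\cup\{v\}$. So $e''$ does not enter $v$. Then $\gamma=0$, except in the second claim when $e''=e'$. In that case $\gamma=u$ and $\ell'(u)\ge0$ by assumption. Since $m\in\{0,1\}$, we get $\psi\le0$.
- Exit points with head $v$ occur only in the second claim. They have $\gamma=0$ and $m=0$.
- Exit points with head in $\mathcal N$ are finitely many and have $m=2$. So $\psi\le0$ at all of them when $C$ is large. No other exit point lies in $\mathcal H_1$.
- In the first claim, the sink points have $m=0$ and $\ell'(\gamma)\ge0$. In the second claim, they lie in $\Sigma_\star\subseteq\mathcal H_2$ and are covered by the first case.

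So $\psi\le0$ on $\mathcal H_1$. Now let $z(e,u)\in\mathcal H$. This point lies in $\Sigma_v$, so $m=0$ and $\ell'(\gamma)\ge0$. Here $\gamma=u$ in the first claim, and $\gamma=M_{e'}u/(2n_v)$ in the second. Both claims follow.

The form in the first claim, composed with $M_\star$, is $\ell$. So $\ell$ is valid at every edge entering $h$. If a form $\ell'$ is valid at every such edge, then following the $c$th cycle backwards shows that $\ell'\circ M_c$ is too. Hence $\ell\circ M_w$ is valid at $e_0$ for every word $w$. By (6), $z_s\in\mathcal H$ implies $s\in\Omega$. This proves (b). ∎

### B. Proof of Theorem 3

We call the elements of $\mathcal X$ rows and those of $\mathcal Y$ columns. Rows and columns will be grouped into classes.

#### 1) Classes

Let $n_0$ be a common denominator of all entries in $\mathcal K$. The *row ports* are the pairs $(i,c)\in\mathcal I\times\{1,\dots,n_0\}$, and $i$ is the *type* of the port $(i,c)$. Column ports are defined in the same way from $\mathcal J$.

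An *action* is a pair $t=(A_t,B_t)$, consisting of $n_0$ row ports and $n_0$ column ports, whose empirical type distributions form a point of $\mathcal K$.

A *row label* is an action or a row port. For a row port $l$, put $A_l=\{l\}$. Let $L$ bound the number of row labels and the number of column labels, and set

$$\kappa=L+1,\qquad N=L\kappa^L .$$

For each row label $l$, create a new set $S_l$ of $N-|A_l|\ge1$ *private* classes, and put $\hat A_l=A_l\cup S_l$. The *row classes* are the row ports and the private classes. There are at most $LN$ of them.

Let $\mathcal D$ be the family consisting of all sets $\hat A_l$ and all singletons of private classes. Put $n_E=\kappa$ if $E$ is one of the sets $\hat A_l$, and $n_E=N$ if $E$ is a private singleton. For a nonempty set $A$ of row classes, define

$$\alpha(A)=|A|\prod_{E\in\mathcal D:\,E\supseteq A}n_E .$$

Then

$$\alpha(A)\le N\kappa,\quad\text{with equality if and only if }A\in\mathcal D. \tag{10}$$

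Indeed, if $A$ contains only ports, then $\alpha(A)\le L\kappa^L=N$. Otherwise $A$ contains a class $\sigma\in S_l$, and the only members of $\mathcal D$ that contain $\sigma$ are $\{\sigma\}$ and $\hat A_l$. There are three cases:

- If $A=\{\sigma\}$, then $\alpha(A)=N\kappa$.
- If $\{\sigma\}\subsetneq A\subseteq\hat A_l$, then $\alpha(A)=|A|\kappa$, which equals $N\kappa$ only for $A=\hat A_l$.
- If $A\not\subseteq\hat A_l$, then $\alpha(A)=|A|\le LN<N\kappa$.

On the column side, define private sets $T_l$, sets $\hat B_l=B_l\cup T_l$, a family $\mathcal D'$, numbers $n_{E'}$ and a function $\alpha'$ in the same way.

A row class and a column class are *compatible*, except in the following three cases.

1. They lie in $S_t$ and $T_{t'}$ for distinct actions $t,t'$.
2. The row class lies in $S_l$ for a row port $l$, and the column class is a port.
3. The column class lies in $T_l$ for a column port $l$, and the row class is a port.

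Two sets of classes are compatible if all their pairs are.

#### 2) The source

Introduce a *tag* $\xi_E\in\{0,\dots,n_E-1\}$ for each $E\in\mathcal D$, and a tag $\zeta_{E'}\in\{0,\dots,n_{E'}-1\}$ for each $E'\in\mathcal D'$.

- A row consists of a row class $\sigma$, values of all the tags $\zeta_{E'}$, and values of the tags $\xi_E$ with $\sigma\notin E$.
- A column consists of a column class $\tau$, values of all the tags $\xi_E$, and values of the tags $\zeta_{E'}$ with $\tau\notin E'$.

A row and a column form a pair in $G$ if their classes are compatible and they agree on every tag that both carry.

Let $f_p(x)=p(i)$ if the class of $x$ is a port of type $i$, and $f_p(x)=\sum_ip(i)$ if it is private. Define $g_q$ in the same way.

#### 3) The largest bicliques

Consider a biclique whose rows have class set $A$ and whose columns have class set $B$. Any one of its columns determines the $\xi$-tags of all its rows. If $E'\not\supseteq B$, some column carries $\zeta_{E'}$, so this tag is the same in all rows. Hence each class in $A$ contributes at most $\prod_{E'\supseteq B}n_{E'}$ rows.

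The same argument applies to the columns, so the size is at most $\alpha(A)\alpha'(B)$. If $A$ and $B$ are compatible, this bound is attained. It is attained exactly by fixing the tags $\xi_E$ with $E\not\supseteq A$ and $\zeta_{E'}$ with $E'\not\supseteq B$, and taking all rows and columns of these classes that agree with the fixed values.

The sets $\hat A_t$ and $\hat B_t$ are compatible for every action $t$. So (10) gives $\beta=(N\kappa)^2$. The largest bicliques are those just described, with $A\in\mathcal D$ and $B\in\mathcal D'$ compatible.

Let $\mathcal X_0$ and $\mathcal Y_0$ be the rows and columns whose class is a port and whose tags are all zero. There is one for each port, and $\mathcal X_0\times\mathcal Y_0\subseteq G$.

**Lemma 3.** *If a largest biclique meets $\mathcal X_0\times\mathcal Y_0$, then the intersection corresponds to $A_t\times B_t$ for an action $t$.*

*Proof.* Both class sets contain a port, so they are $\hat A_l$ and $\hat B_{l'}$ for some labels $l,l'$. Cases 2 and 3 above force $l$ and $l'$ to be actions, and case 1 forces $l=l'$. The biclique contains a row and a column with all tags zero, so all its fixed tags are zero. It therefore contains the all-zero row of every port in $A_l$ and the all-zero column of every port in $B_l$. ∎

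#### 4) Finishing from a point of $\mathcal K$

Say that a protocol is in *state* $(f,g)$ if the posterior is proportional to $1_G(x,y)f(x)g(y)$. If $f=\sum_cf_c$ with $f_c\ge0$, then user 1 can send $c$ with probability $f_c(x)/f(x)$. This leads to the state $(f_c,g)$. User 2 can do the same with $g$.

**Lemma 4.** *If $(a,b)\in\mathcal K$, then from the state $(f_a,g_b)$ a finite protocol always ends in the uniform distribution on a largest biclique.*

*Proof.* Choose a uniformly random set of $n_0$ row ports with type distribution $a$. It contains each port of type $i$ with probability $a(i)$. So $f_a$ is an average of indicator functions, each covering such a set of ports together with all private classes. The same holds for $g_b$.

After one message from each user, the weights are therefore constant on the remaining classes. These are $A_t$, $B_t$ and all private classes, for some action $t$. The users go on as follows.

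1. User 1 announces her class if it lies in $S_{t'}$ for an action $t'\ne t$, and otherwise says that it does not. If she announces it, user 2 partitions his remaining classes into the sets $\hat B_l$, for the ports $l\in B_t$, and private singletons. He announces the part containing his class.
2. If step 1 named no class, user 2 announces his class if it is private and outside $T_t$. If it lies in $T_{t'}$ for an action $t'$, user 1 answers as in step 1, using the sets $\hat A_l$ for $l\in A_t$. If it lies in $T_l$ for a port $l$, the class of user 1 must be private, and she announces it.
3. If no class has been named yet, user 1 announces her class if it lies in $S_l$ for a port $l$. The class of user 2 must then be private, and he announces it.

If no class is named in any step, the remaining classes are $\hat A_t$ and $\hat B_t$. In every branch of positive probability, the remaining classes form compatible sets $A\in\mathcal D$ and $B\in\mathcal D'$.

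Finally, user 1 announces the tags $\zeta_{E'}$ with $E'\not\supseteq B$, and user 2 announces the tags $\xi_E$ with $E\not\supseteq A$. The pairs of $G$ consistent with the transcript now form a largest biclique, and they have equal weight. ∎

#### 5) Proof of (a) and (c)

The maps $p\mapsto f_p$ and $q\mapsto g_q$ are linear, so every tree of splits of $(p,q)$ can be carried out as a protocol. A path of probability $\pi$ that ends at $(p',q')$ is followed with probability

$$\pi\cdot\frac{\sum_{(x,y)\in G}f_{p'}(x)g_{q'}(y)}{\sum_{(x,y)\in G}f_p(x)g_q(y)} .$$

This ratio is bounded by a constant that does not depend on the path. If $(p,q)$ is reducible, the protocol therefore reaches a state $(f_a,g_b)$ with $(a,b)\in\mathcal K$ with probability arbitrarily close to $1$. Lemma 4 then finishes it. In the limit, $I(X;Y|U)\to0$ and $H(X,Y|U)\to\log\beta$, so (2) gives (a).

A product distribution supported in $G$ is supported on a biclique, so its entropy is at most $\log\beta$. Thus $C_{\rm W}\ge H(X,Y)-\log\beta$.

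Under the hypothesis of (c), bilinearity writes $1_G\,f_p\otimes g_q$ as a nonnegative combination of the functions $1_G\,f_a\otimes g_b$ with $(a,b)\in\mathcal K$. By Lemma 4, $P$ is then a mixture of uniform distributions on largest bicliques. Taking $W$ to be the index of the biclique gives $C_{\rm W}=H(X,Y)-\log\beta$. This is (c).

#### 6) Proof of (b)

For a distribution $\mu$ on $G$, let $p_\mu$ and $q_\mu$ be the laws of the row type and the column type, conditioned on $\mathcal X_0\times\mathcal Y_0$. Put

$$\Psi(\mu)=\mu(\mathcal X_0\times\mathcal Y_0)\cdot{\rm dist}\big((p_\mu,q_\mu),\mathcal K\big),$$

with $\Psi(\mu)=0$ if the first factor is zero. The function $\Psi$ is continuous. By Lemma 3, it vanishes on the uniform distribution of every largest biclique.

Suppose $R_{\rm S}\le R_{\rm CO}-\log\beta$, and take the protocols given by (2). Their posteriors $\mu_U$ are random elements of a compact simplex. Along a subsequence, they converge in law to a random distribution $\mu$.

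This limit has expected mutual information $0$ and expected entropy at least $\log\beta$. So $\mu$ is almost surely a product distribution, and its entropy is at most $\log\beta$. Its entropy must then equal $\log\beta$ almost surely, which means that $\mu$ is uniform on a largest biclique. Hence $E\,\Psi(\mu_U)\to0$ along the subsequence.

On the other hand, condition the source on $\mathcal X_0\times\mathcal Y_0$. The inputs become independent, and their types have laws $p$ and $q$. Each message of the protocol is then a split of the pair of posterior type distributions. As in (4),

$$E\,\Psi(\mu_U)\ \ge\ P(\mathcal X_0\times\mathcal Y_0)\,\phi_{\mathcal K}(p,q).$$

Since $P(\mathcal X_0\times\mathcal Y_0)>0$, it follows that $\phi_{\mathcal K}(p,q)=0$. ∎
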